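\documentclass[11pt,a4paper]{article}

\usepackage[centertags,leqno]{amsmath}
\usepackage{amsthm,amssymb}
\usepackage{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newenvironment{pf}{\begin{proof}}{\end{proof}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Trace-norm minimizing maps and sharp volume bounds for the fillings of hyperbolic cone-$3$-manifolds}
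\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The local deformation theory of hyperbolic cone-$3$-manifolds is well developed, but it gives little control once the cone angles move far from their initial values. We obtain such control for the volume, without constructing any deformation. The main result is a sharp inequality: for every negatively curved metric on a closed $3$-manifold, the integral of the square root of the determinant of the Einstein tensor is at most the hyperbolic volume, with equality exactly when the metric embeds locally in Minkowski space as a spacelike hypersurface. It follows from a Schwarz lemma for maps minimizing the trace norm of their differential. We deduce explicit lower bounds, exact to first order, for the volumes obtained by filling or drilling the singular link of a cone-manifold, and for all Dehn fillings along slopes longer than $2\pi$.

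\medskip
\noindent \emph{AMS classification:} 57K32, 53C21, 58E20
\end{abstract}

\section{Introduction}

Mostow rigidity makes the volume of a closed hyperbolic $3$-manifold a topological invariant, but does not tell how to find it. Often what one knows is a singular hyperbolic metric on the manifold, or the complete metric on the complement of a link. Cone-manifolds were introduced by Thurston \cite{Th} to pass from such metrics to the smooth one: the cone angles are varied until they reach $2\pi$, and Schl\"afli's formula records the change of volume along the way. The same scheme is at the heart of the geometrization of orbifolds \cite{BLP}, where the final angles have the form $2\pi/k$.

\medskip

We write $X$ for a closed orientable hyperbolic cone-$3$-manifold whose singular locus is a link $\Sigma=\Sigma_1\cup\dots\cup\Sigma_n$, and $M$ for $X\setminus\Sigma$. The component $\Sigma_i$ has a length $l_i$ and a cone angle $\alpha_i>0$. In an embedded tube around it the metric reads
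\begin{equation}\label{eq:tube}
dr^2+\sinh^2(r)\,d\theta^2+\cosh^2(r)\,dz^2,\qquad \theta\in\R/\alpha_i\Z .
\end{equation}

Small changes of the angles are well understood. Hodgson and Kerckhoff \cite{HK1} proved that cone angles less than $2\pi$ are local coordinates on the space of such structures. Montcouquiol \cite{Mo} and Wei{\ss} \cite{We} extended this to singular graphs, and in \cite{MW} they described deformations in which the vertices split. Much less is known about large changes, because the singular locus may run into itself, even when the angles decrease \cite{Yo}. For a Dehn filling of one cusp, Hodgson and Kerckhoff \cite{HK2} excluded this when the slope has normalized length at least $7.515$. For shorter slopes one gives up constant curvature and uses the negatively curved metrics of the Gromov--Thurston $2\pi$-theorem \cite{BH}. The standard volume estimate obtained in this way is due to Futer, Kalfagianni and Purcell \cite{FKP}:

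\begin{thm}\label{thm:former}
Let $M$ be a complete orientable hyperbolic $3$-manifold of finite volume, and let $C_1,\dots,C_n$ be disjoint horoball neighbourhoods of some of its cusps. Let $s_i$ be a slope on $\partial C_i$ of length $\ell_i>2\pi$. Then the Dehn filling $M(s)$ is hyperbolic, and
$$\Vol M(s)\geq \big(1-(2\pi/\ell_{\min})^2\big)^{3/2}\Vol M .$$
\end{thm}

Its proof rests on the comparison theorem of Besson, Courtois and Gallot \cite{BCG}, which sees only the maximum of the sectional curvature. A modification inside one cusp therefore costs a fixed fraction of the whole volume. The true loss is local: by Neumann and Zagier \cite{NZ} it is asymptotic to $\pi^2\sum_i \operatorname{Area}(\partial C_i)/\ell_i^2$.

\medskip

The purpose of this article is to prove a comparison theorem in which the curvature is integrated rather than bounded. Let $h$ be a metric of negative sectional curvature on a closed $3$-manifold $N$. Its Einstein tensor $G=\Ric-\frac12\Scal\cdot h$ is positive definite, since for a unit vector $\nu$ the number $G(\nu,\nu)$ is minus the curvature of the plane $\nu^\perp$. We view $G$ as an endomorphism and set
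$$\V(h)=\int_N\sqrt{\det G}\;dv_h .$$
This quantity is scale invariant, and equals the volume if $h$ is hyperbolic. By geometrization $N$ has a hyperbolic structure, whose volume we denote by $\Vol N$.

\begin{thm}\label{thm:main}
Every negatively curved metric $h$ on a closed orientable $3$-manifold $N$ satisfies
$$\V(h)\leq\Vol N .$$
Equality holds if and only if $(N,h)$ is locally isometric to a spacelike hypersurface of the Minkowski space $\R^{3,1}$.
\end{thm}

The functional $\V$ was studied by Chow and Hamilton \cite{CH}, who showed that it does not decrease along their cross curvature flow. The inequality would follow from their conjecture that this flow converges to the hyperbolic metric, which is known for hypersurfaces in Minkowski space \cite{ACFM}. If the curvature of $h$ is at most $-1$, then $\det G\geq1$, and we recover the three-dimensional volume bound of \cite{BCG}.

For cone-manifolds, Theorem \ref{thm:main} replaces the missing deformation.

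\begin{thm}\label{thm:cone}
Let $X$ be as above, with arbitrary cone angles, and assume that the open tubes of radii $R_i$ around the $\Sigma_i$ are embedded and disjoint. Let $k_i\geq1$ be integers such that $\alpha_i\cosh R_i>2\pi/k_i$. Then the orbifold $\mathcal O$ with underlying space $X$ and order $k_i$ along $\Sigma_i$ is hyperbolic, and
$$\Vol\mathcal O\geq\Vol X+\sum_{i}\frac{l_i\sinh R_i}{2}\Big(\sqrt{\alpha_i^2\cosh^2R_i-(2\pi/k_i)^2}-\alpha_i\sinh R_i\Big).$$
Moreover, with no condition on the $\alpha_i$ and $R_i$, the complete hyperbolic structure on $M$ satisfies
$$\Vol M\geq\Vol X+\sum_i\frac{\alpha_il_i}{4}\big(1-e^{-2R_i}\big).$$
\end{thm}

The case $k_i=1$ bounds the hyperbolic volume of the manifold underlying $X$. In the cusped case we obtain the following sharpening of Theorem \ref{thm:former}, which has the Neumann--Zagier asymptotics.

\begin{thm}\label{thm:filling}
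Under the assumptions of Theorem \ref{thm:former},
$$\Vol M(s)\geq\Vol M-\sum_{i}\Big(1-\sqrt{1-(2\pi/\ell_i)^2}\Big)\Vol C_i .$$
In particular the exponent $3/2$ in Theorem \ref{thm:former} can be replaced by $1/2$.
\end{thm}

To prove Theorem \ref{thm:main} we look for a map into $(N,h)$ whose Jacobian is controlled pointwise by the curvatures. We use maps minimizing the integral of the \emph{trace norm} of the differential, that is, of the sum of its singular values. Between surfaces these are the one-harmonic maps of Trapani and Valli \cite{TV}, see also \cite{BMS}; related energies appear in \cite{DU}. Stern \cite{St} extracted information on scalar curvature from harmonic maps to the circle. The observation made here, in subsection \ref{sec:identity}, is that wherever a trace-norm minimizer is a local diffeomorphism, it satisfies a pointwise Schwarz lemma involving only the scalar curvature of the source.

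The difficulty is that the trace norm is neither smooth nor strictly convex, so that minimizers have no useful regularity. In section \ref{sec:min} we modify it near the matrices of low rank, and construct a Sobolev map solving the modified problem. In section \ref{sec:schwarz} we show that the Schwarz lemma survives almost everywhere and that no degree is lost. This gives:

\medskip
\noindent{\bf Theorem \ref{thm:degree}.}
{\em Let $f:(Y,g)\to(N,h)$ be a smooth map between closed oriented Riemannian $3$-manifolds, with $h$ negatively curved. Then}
$$|\deg f|\;\V(h)\leq\int_Y\Big(\frac{\Scal_g^-}{6}\Big)^{3/2}dv_g,\qquad \Scal_g^-=\max(-\Scal_g,0).$$

When $h$ is hyperbolic, this inequality is a known consequence of Perelman's work on the Ricci flow, cf.~\cite{AST} and \cite[Section 93]{KL}. What is new is the sharp dependence on the variable curvature of $h$; the proof does not use the Ricci flow. Theorems \ref{thm:main}, \ref{thm:cone} and \ref{thm:filling} are deduced in section \ref{sec:volume}. We do not settle the global rigidity of cone-manifolds with angles less than $2\pi$, and we do not treat singular vertices; see Remark \ref{rem:open}.

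\section{Maps minimizing the trace norm}\label{sec:min}

In this section and the next, $(Y,g)$ and $(N,h)$ are closed, connected, oriented Riemannian $3$-manifolds, $h$ is negatively curved, and $f:Y\to N$ is smooth. The letter $C$ denotes constants depending only on these data, unless stated otherwise. A linear map $B$ between $3$-dimensional Euclidean spaces has singular values $\lambda_1\geq\lambda_2\geq\lambda_3\geq0$, and we put $|B|_1=\lambda_1+\lambda_2+\lambda_3$.

\subsection{A divergence identity}\label{sec:identity}

Let $u:Y\to N$ be a map and $\sigma,\tau$ two sections of $T^*Y\otimes u^*TN$. In an orthonormal frame $(e_i)$ we write $u_i=du(e_i)$, $\sigma_i=\sigma(e_i)$, $\nabla_i\sigma_j=(\nabla_{e_i}\sigma)(e_j)$ and $\dv\sigma=\sum_i\nabla_i\sigma_i$. Consider the vector field
$$W_j=\sum_i\la\nabla_i\sigma_j,\tau_i\ra-\la\dv\sigma,\tau_j\ra .$$
Commuting two covariant derivatives gives the following form of Yano's classical formula \cite{Ya}:
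\begin{equation}\label{eq:yano}
\begin{split}
\dv W={}&\sum_{i,j}\la\nabla_i\sigma_j,\nabla_j\tau_i\ra-\la\dv\sigma,\dv\tau\ra\\
&+\sum_{i,j}\Ric^g_{ij}\la\sigma_j,\tau_i\ra+\sum_{i,j}\la R^h(u_j,u_i)\sigma_j,\tau_i\ra .
\end{split}
\end{equation}
Our sign convention is that $\la R^h(a,b)b,a\ra$ is the sectional curvature for orthonormal $a,b$.

Suppose that $du$ is invertible, with polar decomposition $du=q\circ b$, where $q$ is an isometry and $b$ is symmetric positive. Choose the $e_i$ to be eigenvectors of $b$ at the point under consideration, so that $u_i=\lambda_iq_i$. We set
\begin{gather*}
v=q^*\dv q,\qquad \Q=\sum_{i,j}\la\nabla_iq_j,\nabla_jq_i\ra,\\
\K=\lambda_2\lambda_3\,G(q_1,q_1)+\lambda_3\lambda_1\,G(q_2,q_2)+\lambda_1\lambda_2\,G(q_3,q_3).
\end{gather*}
For $\sigma=\tau=q$ we have $W=-2v$, and \eqref{eq:yano} becomes
\begin{equation}\label{eq:frame}
\dv W=\Q-|v|^2+\Scal_g+2\K .
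\end{equation}
By the inequality of arithmetic and geometric means and Hadamard's inequality,
\begin{equation}\label{eq:amgm}
\K\geq3\big(\lambda_1\lambda_2\lambda_3\sqrt{\det G}\big)^{2/3}.
\end{equation}
Since $q^*du$ is symmetric, the $2$-form $\la q\wedge du\ra$ vanishes. As $d^\nabla du=0$, differentiation gives $\la d^\nabla q\wedge du\ra=0$. This relation determines the sign of $\Q$.

\begin{lemma}\label{lem:sign}
At a point where $du=q\circ b$ is invertible and $\la d^\nabla q\wedge du\ra=0$, we have $\Q\geq0$.
\end{lemma}

\begin{pf}
Write $\nabla_iq_j=\sum_kc_{ijk}q_k$, so that $c_{ijk}=-c_{ikj}$. With $x=c_{123}$, $y=c_{231}$ and $z=c_{312}$,
$$\Q=\sum_{i,j,k}c_{ijk}c_{jik}=\sum_{i,k}c_{iik}^2-2(xy+yz+zx).$$
Let $a_1=y+z$, $a_2=z+x$, $a_3=x+y$. The assumption reads $\lambda_1a_1+\lambda_2a_2+\lambda_3a_3=0$. Hence one of the $a_i$, say $a_3$, satisfies $a_3(a_1+a_2)\leq0$. It follows that
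$$-4(xy+yz+zx)=(a_1-a_2)^2+a_3^2-2a_3(a_1+a_2)\geq0 .\qedhere$$
\end{pf}

The Euler--Lagrange equation of $\int|du|_1$ at a local diffeomorphism is $\dv q=0$. Thus \eqref{eq:frame}, \eqref{eq:amgm} and Lemma \ref{lem:sign} show that a smooth critical point satisfies
$$\lambda_1\lambda_2\lambda_3\sqrt{\det G}\leq(\Scal_g^-/6)^{3/2}$$
wherever it has rank $3$. This is the Schwarz lemma mentioned in the introduction.

\begin{rem}\label{rem:weak}
We will need these formulas for $u\in W^{1,2}(Y,N)$. Fix a global orthonormal frame of $N$. Pull-back by $u$ commutes with $d$ on $1$-forms, as one sees by embedding $N$ in a Euclidean space and mollifying $u$. The pulled-back coframe and connection forms are therefore in $L^2$, their exterior derivatives are in $L^1$, and they satisfy the structure equations. In particular $d^\nabla du=0$ weakly, and the Leibniz rule holds for products of $du$ with elements of $W^{1,2}\cap L^\infty$. By mollifying the connection forms and $\sigma$, one also sees that \eqref{eq:yano} holds weakly when $\sigma=\tau\in W^{1,2}\cap L^\infty$. In that case $W\in L^2$ and the right-hand side is in $L^1$, so test functions in $W^{1,2}\cap L^\infty$ are allowed.
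\end{rem}

\subsection{A modified trace norm}

Fix $\eps\in(0,1]$. Let $\kappa$ be the even convex $C^1$ function given by $\kappa(\lambda)=|\lambda|$ for $|\lambda|\geq\eps/2$, and by $\kappa(\lambda)=\lambda^2/\eps+\eps/4$ otherwise. For a $3\times3$ matrix $B$ we put
\begin{gather*}
t_i=\kappa(\lambda_i),\qquad m=\Big(\frac1{t_1}+\frac1{t_2}+\frac1{t_3}\Big)^{-1},\qquad w=\max\Big(1-\frac m\eps,0\Big),\\
F(B)=t_1+t_2+t_3+\frac\eps2w^2 .
\end{gather*}
Thus $F(B)=|B|_1$ when $w=0$. The particular form of the last term is what makes Lemma \ref{lem:pressure} below work.

\begin{lemma}\label{lem:F}
The function $F$ is convex with Lipschitz gradient $S=DF(B)$, and $|B|_1\leq F(B)\leq|B|_1+2\eps$. Moreover:
\begin{enumerate}
\item The matrix $S$ has the same singular directions as $B$. Its singular values $s_i$ lie in $[0,1]$, and $s_i\geq1/2$ if $\lambda_i\geq\eps$.
\item There is an absolute constant $c_0>0$ such that, for all $B,B'$,
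$$\la S-S',B-B'\ra\geq c_0\,\eps\big(|S-S'|^2+(w-w')^2\big).$$
\item The matrix $S$ is orthogonal if and only if $w=0$. If $w>0$, then $\lambda_3<3\eps$.
\item If all $s_i>0.99$, then $w<0.09$, $t_i=\lambda_i$, and in terms of the polar decomposition $B=qb$,
$$S=q(1-H),\qquad H=wm^2\,b^{-2}.$$
\end{enumerate}
\end{lemma}

\begin{pf}
We use the following fact \cite{Le}. A convex differentiable function on $\R^3$, invariant under permutations and sign changes, defines through the singular values a convex differentiable function of $B$, whose gradient is computed in the singular bases.

The function $m$ is concave in $(t_1,t_2,t_3)$, with $\partial m/\partial t_i=m^2/t_i^2<1$. For $a\in[0,1]$ the function $F_a=\sum t_i+a(\eps-m)$ is therefore convex and increasing in the $t_i$, hence convex in $B$. We have $F=\max_{a\in[0,1]}(F_a-\eps a^2/2)$, and the maximum is attained at $a=w$. So $F$ is convex, and
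$$s_i=\kappa'(\lambda_i)\big(1-wm^2/t_i^2\big).$$
This formula gives 1, because $wm^2\leq4\eps^2/27$. It also gives 3, because $\min t_i/3\leq m<\min t_i$. The bounds on $F$ are immediate.

Since $t_i\geq\eps/4$, the $s_i$ are Lipschitz in $\lambda$ with constant $C_0/\eps$, where $C_0$ is absolute. By the fact recalled above, $\frac{C_0}{2\eps}|B|^2-F(B)$ is convex. Hence $DF$ is $C_0/\eps$-Lipschitz and $\la S-S',B-B'\ra\geq\frac{\eps}{C_0}|S-S'|^2$. By strong concavity in $a$,
\begin{align*}
F(B')&\geq F_w(B')-\tfrac\eps2w^2+\tfrac\eps2(w-w')^2\\
&\geq F(B)+\la S,B'-B\ra+\tfrac\eps2(w-w')^2 .
\end{align*}
Exchanging $B$ and $B'$ and adding, we get $\la S-S',B-B'\ra\geq\eps(w-w')^2$. This proves 2.

Finally, if all $s_i>0.99$, then $w/9\leq wm^2/t_3^2<0.01$. So $t_i>m>\eps/2$ for all $i$, whence $t_i=\lambda_i$, and 4 follows.
\end{pf}

Let $\mathcal U$ be the open set of matrices whose singular values lie in $(0.99,1)$. If $S=DF(B)\in\mathcal U$, then $H=1-(S^*S)^{1/2}$ is positive definite and
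\begin{equation}\label{eq:inverse}
w=(\tr H^{1/2})^2,\qquad m=\eps(1-w),\qquad b=m\sqrt w\,H^{-1/2}.
\end{equation}
So on $\mathcal U$ the matrix $B$ is a smooth function of $S$, and so is the positive number
$$p=\frac{wm^2}{\det b}=\frac{\sqrt{\det H}}{\eps(1-w)\sqrt w}\,.$$
As $p$ tends to $0$ with the smallest eigenvalue of $H$, it extends continuously by zero to all matrices with singular values in $(0.99,1.01)$.

\subsection{Existence and estimates}

Let $\mathcal N\to Y$ be the flat bundle $(\tilde Y\times\tilde N)/\pi_1Y$, where $\pi_1Y$ acts on $\tilde N$ through $f$. Its fibres are Hadamard manifolds, and $f$ defines a section of it. Every section $u$ projects to a map $Y\to N$, which we also call $u$.

For $y$ in the fibre over $x$, let $\varrho(x,y)$ be the distance from $f(x)$ to $y$ in this fibre. For $\eta\in(0,1]$ we set $V=\eta\varrho^2/2$. We denote by $\nabla V$ and $\Hess V$ its gradient and Hessian along the fibres. Along a section $u$,
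\begin{equation}\label{eq:V}
\begin{gathered}
\nabla_i(\nabla V)=\Hess V(u_i)+M_i,\\
\eta\leq\Hess V\leq C\eta(1+\varrho),\qquad|M_i|\leq\eta L,
\end{gathered}
\end{equation}
where $L$ is the Lipschitz constant of $f$. These bounds are the usual comparison estimates; the last one holds because the inverse of the exponential map of $\tilde N$ is $1$-Lipschitz. A section is of class $W^{1,2}$ if it has finite Dirichlet energy and $\varrho(x,u)\in L^2$. In that case $\varrho(x,u)\in L^6$.

\begin{prop}\label{prop:exist}
For all $\eps,\eta\in(0,1]$ there is a $W^{1,2}$ section $u$ such that $S=DF(du)$ and $w=w(du)$ are in $W^{1,2}$, and
$$\dv S=\nabla V,\qquad\Lambda^2du\in L^{3/2},\qquad\eta\int_Y|du|^2\leq C .$$
The constant $C$ does not depend on $\eps$ or $\eta$.
\end{prop}

\begin{pf}
For $\delta\in(0,1]$, the direct method gives a section $u=u_\delta$ minimizing
$$\int_Y F(du)+\frac\delta2|du|^2+V(x,u).$$
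Comparison with $f$ yields
\begin{equation}\label{eq:energy}
\int_Y|du|+\delta|du|^2+\eta\varrho^2\leq C .
\end{equation}

\emph{Regularity of $u_\delta$.} In this paragraph constants may depend on all the parameters. Let $E(r)$ be the integral of $|du|^2$ over a small ball $B_r\subset Y$. Let $\bar u:B_r\to\tilde N$ be the harmonic map with the same boundary values \cite{KS}, and $\bar E\leq E(r)$ its energy. The Bochner formula gives $|d\bar u|^2\leq Cr^{-3}\bar E$ on $B_{r/2}$. The midpoint of $u$ and $\bar u$ has differential of norm at most $\frac12(|du|+|d\bar u|)$ and energy at least $\bar E$. Therefore
$$\int_{B_r}(|du|-|d\bar u|)^2\leq2(E(r)-\bar E).$$
We have $\|d(u,\bar u)\|_{L^2(B_r)}\leq CrE(r)^{1/2}$ by the Poincar\'e inequality, and $\|\varrho\|_{L^2(B_r)}\leq Cr$. So the minimality of $u$ implies
$$E(r)-\bar E\leq C\big(r^3+r^{3/2}E(r)^{1/2}+r^2E(r)\big).$$
Consequently, for every $\theta>0$, all sufficiently small $r$ and all $r'\leq r$,
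$$E(r')\leq C\big((r'/r)^3+\theta\big)E(r)+C_\theta r^3 .$$
The iteration lemma \cite[Ch.~III, Lemma 2.1]{Gi} gives $E(r)\leq Cr^2$, so $u$ is H\"older continuous. It solves the Euler--Lagrange equation
$$\dv T=\nabla V,\qquad T=S+\delta\,du .$$
In coordinates this is a strongly monotone system with locally Lipschitz coefficients and natural quadratic growth. The difference quotient method then gives $u\in W^{2,2}$; the quadratic terms are absorbed thanks to the bound $E(r)\leq Cr^2$, cf.~\cite[Theorem 1.11.1$'$ and Lemma 5.4.1]{Mor}. In particular $du$, $S$, $T$ and $w$ are in $W^{1,2}\subset L^6$.

\emph{Uniform estimates.} By approximation we may integrate \eqref{eq:yano} with $\sigma=T$ and $\tau=du$. We consider the four terms in turn.

Since $\nabla_ju_i=\nabla_iu_j$, the first term is $\la\nabla T,\nabla du\ra$. It is at least $c_0\eps(|\nabla S|^2+|\nabla w|^2)$ almost everywhere, by Lemma \ref{lem:F}(2) applied to difference quotients in parallel frames. The integral of the second term is
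$$-\int_Y\la\nabla V,\dv du\ra=\int_Y\sum_i\la\nabla_i(\nabla V),u_i\ra\geq\eta\int_Y|du|^2-C,$$
by \eqref{eq:V} and \eqref{eq:energy}. The integral of the third term is bounded by \eqref{eq:energy}. The fourth term equals $\sum_{i\neq j}|K_{ij}|\lambda_i^2\lambda_j(s_j+\delta\lambda_j)$, where the $K_{ij}$ are sectional curvatures of $h$. Hence
\begin{equation}\label{eq:bochner}
\int_Y\eps\big(|\nabla S|^2+|\nabla w|^2\big)+\eta|du|^2+\lambda_1^2\lambda_2s_2\leq C .
\end{equation}
Now $(\lambda_1\lambda_2)^{3/2}$ is at most $2\lambda_1^2\lambda_2s_2$ where $\lambda_2\geq\eps$, and at most $1+\lambda_1^2$ elsewhere. So $\Lambda^2du_\delta$ is bounded in $L^{3/2}$, uniformly in $\delta$.

\emph{The limit $\delta\to0$.} We work in the frames of Remark \ref{rem:weak}. Along a subsequence, $u_\delta$ converges in $L^2$ to a section $u$, and $du_\delta\to du$ weakly in $L^2$. The $2\times2$ minors converge as distributions, so $\Lambda^2du\in L^{3/2}$. By \eqref{eq:bochner}, $S_\delta$ and $w_\delta$ converge weakly in $W^{1,2}$ and strongly in $L^2$. Let $S$ be the limit of $S_\delta$. Passing to the limit in $\int\la S_\delta-DF(B'),du_\delta-B'\ra\geq0$, for arbitrary $B'\in L^2$, we find $S=DF(du)$ by Minty's argument. Lemma \ref{lem:F}(2) then shows that $w_\delta\to w(du)$ in $L^2$. Finally $\delta\int|du_\delta|^2\to0$ by \eqref{eq:bochner}, so the Euler--Lagrange equation converges to $\dv S=\nabla V$.
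\end{pf}

\section{The Schwarz lemma and the degree}\label{sec:schwarz}

We fix $\eps$, $\eta$ and a section $u$ given by Proposition \ref{prop:exist}. Consider the measurable sets
$$Y_0=\{S\text{ is orthogonal}\},\qquad Y_1=\{S\in\mathcal U\}.$$
By Lemma \ref{lem:F}, their union is the set where all $s_i>0.99$. On this union $du$ is invertible and has the same orthogonal polar factor $q$ as $S$. Since $q$ is a smooth function of $S$, the quantities $\nabla q$, $v$ and $\Q$ are defined almost everywhere there, and $|\nabla q|\leq C|\nabla S|$. We put
$$\xi=v-q^*\nabla V .$$

On $Y_0$ the equation of $u$ is that of the unmodified trace norm. But $Y_0$ need not be open, and \eqref{eq:frame} involves the divergence of $v$. We therefore have to control the flux of $\xi$ out of $Y_0$. It turns out that this flux has a sign.

\subsection{The sign of the flux}

\begin{lemma}\label{lem:pressure}
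Almost everywhere on $Y_0$ we have $\xi=0$ and $\Q\geq0$. Almost everywhere on $Y_1$ we have
$$\la\xi,\nabla\log p\ra\geq-C\big(|\nabla S|^2+|\nabla w|^2\big).$$
\end{lemma}

\begin{pf}
On $Y_0$ we have $S=q$, hence $\nabla S=\nabla q$ almost everywhere, and $\xi=0$. The $2$-form $\la S\wedge du\ra$ vanishes on all of $Y$, because $S^*du$ is symmetric. By Remark \ref{rem:weak}, $\la d^\nabla S\wedge du\ra=0$ almost everywhere. So Lemma \ref{lem:sign} applies on $Y_0$.

On $Y_1$, $du$ is a smooth function of $S$ by \eqref{eq:inverse}. Thus $\vartheta(S)du\in W^{1,2}$ for every $\vartheta\in C_c^\infty(\mathcal U)$, which defines $\nabla du$ almost everywhere on $Y_1$. The Leibniz rule and $d^\nabla du=0$ show that $\nabla_iu_j=\nabla_ju_i$ there.

At such a point, diagonalize $b$ and define $c_{ijk}$ as in Lemma \ref{lem:sign}, so that $v_i=\sum_{j\neq i}c_{jji}$. Write $\partial_i\lambda_j$ for $(\nabla_ib)_{jj}$, and let $k=wm^2$ and $H_i=k/\lambda_i^2$. For $j\neq i$, the $q_j$-component of $\nabla_iu_j=\nabla_ju_i$ reads
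$$(\nabla_jb)_{ij}=\partial_i\lambda_j+\lambda_ic_{jji}.$$
Differentiating $H=kb^{-2}$ gives
$$(\nabla_iH)_{ii}=H_i\Big(\partial_i\log k-2\frac{\partial_i\lambda_i}{\lambda_i}\Big),\qquad(\nabla_jH)_{ij}=-H_i\Big(\frac{\lambda_i}{\lambda_j^2}+\frac1{\lambda_j}\Big)(\nabla_jb)_{ij}.$$
Since $S=q(1-H)$, we obtain
\begin{align*}
\la\dv S,q_i\ra&=\sum_{j\neq i}(1-H_j)c_{jji}-\sum_j(\nabla_jH)_{ij}\\
&=v_i+\sum_{j\neq i}\sqrt{H_iH_j}\,c_{jji}-H_i\Big(\partial_i\log k-\sum_j\frac{\partial_i\lambda_j}{\lambda_j}-\lambda_i\sum_j\frac{\partial_i\lambda_j}{\lambda_j^2}\Big).
\end{align*}
The first two terms in the last bracket add up to $\partial_i\log p$. For the third one we use $\sum_j\partial_i\lambda_j/\lambda_j^2=\partial_im/m^2$, together with $m=\eps(1-w)$ and $H_i\lambda_i=m\sqrt{wH_i}$. As $\dv S=\nabla V$, the result is
$$\xi_i=H_i\,\partial_i\log p+\sqrt{H_i}\;r_i,\qquad r_i=\frac{\sqrt w\,\partial_iw}{1-w}-\sum_{j\neq i}\sqrt{H_j}\,c_{jji}.$$
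Completing the square, we get $\la\xi,\nabla\log p\ra\geq-\frac14\sum_ir_i^2$, which proves the claim.
\end{pf}

\begin{prop}\label{prop:schwarz}
Almost everywhere on $Y_0$,
$$\lambda_1\lambda_2\lambda_3\sqrt{\det G}\leq\big(\Scal_g^-/6+\eta L\big)^{3/2}.$$
\end{prop}

\begin{pf}
Let $\chi$ and $\hat\chi$ be smooth functions on matrices with values in $[0,1]$, depending only on the singular values. We require that $\chi=1$ near the orthogonal group, that $\hat\chi=1$ near the support of $\chi$, and that $\hat\chi$ has compact support in the set where all singular values lie in $(0.99,1.01)$. Then $\sigma=\hat\chi(S)q$ is in $W^{1,2}\cap L^\infty$.

Let $\varphi$ be smooth and non-increasing, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For a smooth function $\zeta\geq0$ on $Y$ and $a>0$, put
$$\psi_a=\zeta\,\chi(S)\,\varphi(p/a).$$
The product $\chi\,\varphi(p/a)$ is a smooth function of $S$, because $p$ is continuous, and smooth where it is positive. So $\psi_a\in W^{1,2}\cap L^\infty$. As $a\to0$, it converges pointwise and boundedly to $\zeta\mathbf 1_{Y_0}$.

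We test \eqref{eq:yano}, for $\sigma=\tau$, against $\psi_a$. Where $\chi(S)\neq0$ we have $\sigma=q$, so the right-hand side is that of \eqref{eq:frame}, and $W=-2v=-2(\xi+Z)$ with $Z=\sigma^*\nabla V$. By \eqref{eq:V}, $Z\in L^2$ and $\dv Z\in L^1$. Integrating the term in $Z$ by parts, we get
\begin{equation}\label{eq:tested}
\int_Y\psi_a\big(\Q-|v|^2+\Scal_g+2\K+2\dv Z\big)=2\int_Y\la\xi,\nabla\psi_a\ra .
\end{equation}
Since $\xi=0$ on $Y_0$, the last integral equals
$$\int_{Y_1}\varphi(p/a)\,\la\xi,\nabla(\zeta\chi(S))\ra+\int_{Y_1}\zeta\chi(S)\,\frac pa\,\varphi'(p/a)\,\la\xi,\nabla\log p\ra .$$
The first term tends to $0$ by dominated convergence, as $p>0$ on $Y_1$. In the second, $\varphi'\leq0$. By Lemma \ref{lem:pressure} this term is at most a constant times $\int_{\{0<p<a\}}(|\nabla S|^2+|\nabla w|^2)$, which also tends to $0$.

We let $a\to0$ in \eqref{eq:tested}. As $\zeta\geq0$ is arbitrary,
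$$\Q-|v|^2+\Scal_g+2\K+2\dv Z\leq0\quad\text{almost everywhere on }Y_0 .$$
On $Y_0$ we have $\Q\geq0$ and $\dv q=\nabla V$. Hence $|v|=|\nabla V|$, and by \eqref{eq:V}
$$\dv Z=|\nabla V|^2+\sum_i\lambda_i\Hess V(q_i,q_i)+\sum_i\la q_i,M_i\ra\geq|\nabla V|^2-3\eta L .$$
Therefore $\Scal_g+2\K\leq6\eta L$, and we conclude with \eqref{eq:amgm}.
\end{pf}

\subsection{The degree}

A $W^{1,2}$ map in dimension $3$ can lose degree by opening cavities. This is prevented by the integrability of $\Lambda^2du$, which came from the negative curvature of $h$. We use the following theorem of M\"uller, Qi and Yan \cite[Theorem 3.2]{MQY}: if $u$ is a $W^{1,2}$ map from an open subset of $\R^3$ to $\R^3$ with $\Lambda^2du\in L^{3/2}$, and if $\vartheta$ is a $C^1$ $2$-form on $\R^3$ with bounded derivative, then $d(u^*\vartheta)=u^*d\vartheta$ as distributions.

\begin{lemma}\label{lem:degree}
Let $u$ be a $W^{1,2}$ section of $\mathcal N$ with $\Lambda^2du\in L^{3/2}$. Then $\int_Yu^*\omega=\deg f\int_N\omega$ for every smooth $3$-form $\omega$ on $N$.
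\end{lemma}

\begin{pf}
Note that $|\det du|\leq|\Lambda^2du|^{3/2}$ is integrable. Assume first that $\varrho(x,u)$ is bounded. The bundle $\mathcal N$ retracts onto the section $f$. So the pull-backs to $\mathcal N$ of $\omega$ and of $f^*\omega$ differ by an exact form $d\vartheta$, and it suffices to show that $d(u^*\vartheta)=u^*d\vartheta$.

This is a local statement. In a trivialization with coordinates $(x,y)$, the coefficients of $\vartheta$ can be approximated, in $C^1$ on compact sets, by finite sums of products of a function of $x$ and a function of $y$. For such products, the terms in $dy\wedge dy$ are covered by the theorem just quoted. The other terms only require $u\in W^{1,2}$.

In general, let $u^\rho(x)$ be the nearest point projection of $u(x)$ to the ball of radius $\rho$ around $f(x)$ in the fibre. This projection is $1$-Lipschitz in the point and $2$-Lipschitz in the centre. Hence $\Lambda^2du^\rho\in L^{3/2}$, and
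$$|\det du^\rho|\leq C\big(1+|du|+|\Lambda^2du|+|\det du|\big).$$
We apply the first case to $u^\rho$ and let $\rho\to\infty$.
\end{pf}

\begin{thm}\label{thm:degree}
Let $f:(Y,g)\to(N,h)$ be a smooth map between closed oriented Riemannian $3$-manifolds, with $h$ negatively curved. Then
$$|\deg f|\;\V(h)\leq\int_Y\Big(\frac{\Scal_g^-}{6}\Big)^{3/2}dv_g .$$
\end{thm}

\begin{pf}
Apply Lemma \ref{lem:degree} to the section of Proposition \ref{prop:exist} and to $\omega=\sqrt{\det G}\,dv_h$. On $Y_0$ we use Proposition \ref{prop:schwarz}. Outside $Y_0$ we have $\lambda_3<3\eps$ by Lemma \ref{lem:F}(3), so $|u^*\omega|\leq C\eps|du|^2$. Therefore
$$|\deg f|\;\V(h)\leq\int_Y\big(\Scal_g^-/6+\eta L\big)^{3/2}dv_g+\frac{C\eps}{\eta}\,,$$
with $C$ independent of $\eps$ and $\eta$. We let $\eps\to0$ and then $\eta\to0$.
\end{pf}

\section{Volume bounds}\label{sec:volume}

\subsection{Negatively curved metrics}

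We can now prove the main result.

\medskip
\noindent{\bf Theorem \ref{thm:main}.}
{\em Every negatively curved metric $h$ on a closed orientable $3$-manifold $N$ satisfies $\V(h)\leq\Vol N$. Equality holds if and only if $(N,h)$ is locally isometric to a spacelike hypersurface of $\R^{3,1}$.}

\begin{pf}
The inequality is Theorem \ref{thm:degree} for the identity map, with $g$ the hyperbolic metric.

For the equality case we compute a first variation of $\V$; this is a variant of the monotonicity formula of \cite{CH}. Let $e$ be an oriented orthonormal coframe, viewed as an $\R^3$-valued $1$-form, and let $A$ be its Levi-Civita connection form. Combining the wedge product with the scalar and vector products of $\R^3$, we have
$$d_Ae=de+A\times e=0,\qquad\Omega=dA+\tfrac12A\times A=G*e .$$
Set $\Pi=\sqrt{\det G}\;G^{-1}$ and $\theta=\Pi e$. Then $\Omega=\frac12\theta\times\theta$ and $\V(h)=\int\theta^1\wedge\theta^2\wedge\theta^3$. The tensors $\pm\Pi$ are the only solutions of the Gauss equation of a spacelike hypersurface in $\R^{3,1}$. So $h$ embeds locally if and only if the Codazzi equation $d_A\theta=0$ holds. In that case $\theta$ is an orthonormal coframe for a hyperbolic metric of volume $\V(h)$, and equality follows from Mostow rigidity.

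Conversely, if equality holds, then $h$ maximizes $\V$ on an open set of metrics. For any variation, $\dot\Omega=\theta\times\dot\theta=d_A\dot A$, whence
$$\dot\V=\int\dot\theta\cdot\Omega=\frac12\int\theta\cdot d_A\dot A=\frac12\int d_A\theta\cdot\dot A .$$
Write $d_A\theta=t*e$ for a matrix $t$. Differentiating $e\cdot\theta=0$ gives $\tr t=0$. The Bianchi identity $d_A\theta\times\theta=0$ says that $t\Pi$ is symmetric. We choose the variation $\dot e=\theta$. The linearized structure equation $d_A\theta+\dot A\times e=0$ then has the solution $\dot A=t^*e$, where $t^*$ is the transpose of $t$. Thus
$$0=\dot\V=\frac12\int\tr(t^2)\,dv_h .$$
Since $t$ is conjugate to the symmetric matrix $\Pi^{-1/2}t\,\Pi^{1/2}$, it vanishes.
\end{pf}

\begin{rem}\label{rem:orb}
The inequality also holds for closed orientable negatively curved $3$-orbifolds. Such an orbifold is hyperbolic by geometrization \cite{BLP}. It therefore has a finite cover which is a manifold, and both sides are multiplicative under finite covers.
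\end{rem}

\subsection{Filling by a solid torus}

Consider metrics of the form
$$dr^2+a(r)^2d\theta^2+b(r)^2dz^2,\qquad\theta\in\R/2\pi\Z,$$
on the quotient by a screw motion $(\theta,z)\mapsto(\theta+\theta_0,z+l)$. Their curvature operator is diagonal, with eigenvalues $-a''/a$, $-b''/b$ and $-a'b'/ab$. The curvature is thus negative when $a$, $b$ and their first two derivatives are positive. The contribution of an interval of radii to $\V$ is then
\begin{equation}\label{eq:torus}
2\pi l\int\sqrt{a'a''\,b'b''}\;dr .
\end{equation}
Unlike the volume or the curvature bounds, this does not depend on the speed at which the curve $(a',b')$ is traversed.

\begin{lemma}\label{lem:fill}
Let such a negatively curved metric be given near $r=r_0$, and let $k\geq1$ be an integer. Assume that $a'>1/k$ and $ab'\leq a'b$ at $r_0$. Then the region $r\leq r_0$ can be replaced by a negatively curved solid torus, whose meridian is the $\theta$-circle and whose core has cone angle $2\pi/k$. The resulting orbifold metric can be chosen smooth, and unchanged outside an arbitrarily small neighbourhood of the solid torus. The contribution of the solid torus to $\V$ can be made arbitrarily close to
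$$\pi l\,b'(r_0)\sqrt{a'(r_0)^2-k^{-2}}\,,$$
with an arbitrarily small change in the remaining contribution.
\end{lemma}

\begin{pf}
Define $\rho>0$ and $c>0$ by $\cosh\rho=ka'(r_0)$ and $c\sinh\rho=ka(r_0)$. For $s\in[0,c\rho]$, put
$$a_0(s)=\frac ck\sinh(s/c),\qquad b_0'(s)=b'(r_0)\,\frac{\sinh(s/c)}{\sinh\rho},\qquad b_0(c\rho)=b(r_0).$$
At $s=c\rho$ these functions match $a$ and $b$ to first order. The ratio $b_0'/a_0'$ is strictly increasing, so
$$b(r_0)-b_0(0)=\int_0^{c\rho}b_0'\,ds<\frac{b'(r_0)}{a'(r_0)}\,a(r_0)\leq b(r_0).$$
Hence $b_0$ is positive. As $a_0$ is odd with $a_0'(0)=1/k$ and $b_0$ is even, they define a smooth orbifold metric on a solid torus. It is negatively curved, including along the core. The integral \eqref{eq:torus} equals $\pi l\,b'(r_0)\sinh(\rho)/k$, which is the stated value.

After gluing, the warping functions are $C^1$ and piecewise smooth, with second derivatives between two positive constants near the junction. Mollify them near the junction and patch with a fixed cut-off function. For a small mollification parameter the second derivatives stay between positive constants. They converge almost everywhere, so \eqref{eq:torus} converges.
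\end{pf}

\subsection{Hyperbolic cone-$3$-manifolds}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
By continuity we may decrease the $R_i$ slightly, and so assume that somewhat larger tubes are embedded and disjoint. The metric \eqref{eq:tube} corresponds to $a=\frac{\alpha_i}{2\pi}\sinh r$, $b=\cosh r$ and $l=l_i$. The assumptions of Lemma \ref{lem:fill} hold at $r_0=R_i$, with $k=k_i$. We replace each tube, of volume $\frac12\alpha_il_i\sinh^2R_i$, by a solid torus contributing approximately
$$\frac{l_i\sinh R_i}2\sqrt{\alpha_i^2\cosh^2R_i-(2\pi/k_i)^2}$$
to $\V$. Outside the tubes $\det G=1$. The result is a negatively curved metric on $\mathcal O$, and Theorem \ref{thm:main} with Remark \ref{rem:orb} gives the first inequality.

The manifold $M$ has a complete hyperbolic structure \cite{Ko}, and $\mathcal O$ is an orbifold Dehn filling of it. The condition on the $k_i$ holds as soon as they are large. As they all tend to infinity, $\Vol\mathcal O$ tends to $\Vol M$ by Thurston's Dehn filling theorem \cite{Th}. Since $2\sinh R\,(\cosh R-\sinh R)=1-e^{-2R}$, the second inequality follows.
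\end{proof}

\begin{rem}
For fixed $l_i$ and $R_i$, and $\alpha_i$ close to $2\pi/k_i$, the $i$-th term in the first inequality is $\frac12l_i(\alpha_i-2\pi/k_i)$ up to second order. This is exactly the value given by Schl\"afli's formula.

The second inequality applies in particular to a simple closed geodesic $\gamma$ of length $l$ and tube radius $R$ in a closed orientable hyperbolic $3$-manifold $N$. It gives
$$\Vol(N\setminus\gamma)\geq\Vol N+\frac{\pi l}2\big(1-e^{-2R}\big).$$
This complements the upper bound of \cite{AST}. The constant $\pi/2$ is optimal, by the asymptotics of \cite{NZ} for short geodesics.
\end{rem}

\begin{rem}\label{rem:open}
In Theorem \ref{thm:cone} the structure with which $X$ is compared has cone angles $2\pi/k_i$. If arbitrary angles less than $2\pi$ were allowed in their place, it would follow that two cone-manifold structures with the same singular link and the same angles have the same volume. We do not prove this. The estimates of section \ref{sec:min} use a smooth source and a negatively curved target, and for cone angles between $\pi$ and $2\pi$ we cannot exclude a loss of degree along the singular locus.
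\end{rem}

\subsection{The cusped case}

\begin{proof}[Proof of Theorem \ref{thm:filling}]
Assume first that all the cusps are filled. After shrinking the $C_i$ slightly, we may suppose that their closures are embedded and disjoint. Let $A_i=2\Vol C_i$ be the area of $\partial C_i$. We take the $\theta$-circles parallel to $s_i$. The cusp metric then corresponds to
$$a=\frac{\ell_i}{2\pi}e^r,\qquad b=e^r,\qquad l=\frac{A_i}{\ell_i},$$
with $\partial C_i$ at $r=0$. Here $ab'=a'b$, and $a'(0)>1$ because $\ell_i>2\pi$. Lemma \ref{lem:fill} with $k=1$ replaces $C_i$ by a solid torus contributing approximately
$$\pi\,\frac{A_i}{\ell_i}\sqrt{\frac{\ell_i^2}{4\pi^2}-1}=\sqrt{1-(2\pi/\ell_i)^2}\;\Vol C_i$$
to $\V$. Theorem \ref{thm:main} gives the inequality.

If some cusps are left unfilled, then $M(s)$ is hyperbolic by Theorem \ref{thm:former}. We choose small neighbourhoods of these cusps and fill them along slopes whose lengths tend to infinity. The corresponding terms in the inequality tend to zero, and the volumes of the resulting closed manifolds tend to $\Vol M(s)$ \cite{Th}. The last assertion follows from $\sum_i\Vol C_i\leq\Vol M$.
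\end{proof}

For long slopes, the $i$-th term in Theorem \ref{thm:filling} is $\pi^2A_i/\ell_i^2+O(\ell_i^{-4})$, in agreement with \cite{NZ}. The bound also remains useful near the threshold $2\pi$. For the figure-eight knot complement, the maximal cusp has volume $\sqrt3$, and the slope $6$ has length $\sqrt{48}$. Its normalized length is about $3.72$, outside the range of \cite{HK2}. The filled manifold has volume about $1.28$; Theorem \ref{thm:former} gives the lower bound $0.15$, and Theorem \ref{thm:filling} gives $1.02$.

\end{document}
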